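\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in, bottom=1in, left=1.2in, right=1.2in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\bA}{\mathbf A}
\newcommand{\cE}{\mathcal E}
\newcommand{\Om}{\Omega}
\newcommand{\bOm}{\overline\Omega}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\e}{\epsilon}
\newcommand{\nb}{\nabla}
\newcommand{\pd}{\partial}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diam}{diam}
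\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}
\title{Partial regularity and short time regularity\\ of Navier-Stokes flows up to rough boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Caffarelli-Kohn-Nirenberg theorem, and short time regularity for locally $L^3$ data, up to the no-slip boundary of any uniform domain in $\R^3$. This class contains all bounded Lipschitz domains and many domains with fractal boundary. As applications we obtain concentration of the $L^3$ norm at Type I boundary singularities, and the $L^\infty_tL^3_x$ regularity criterion under a cone condition.
\end{abstract}

\section{Introduction}

Let $\Om\subsetneq\R^3$ be a domain filled with a viscous incompressible fluid that sticks to the wall. The velocity $v$ and the pressure $\pi$ solve
\begin{equation}\label{NS}\tag{\textsc{ns}}
\pd_tv-\Delta v+v\cdot\nb v+\nb\pi=0,\quad \div v=0,\quad v|_{\pd\Om}=0,\quad v|_{t=0}=v_0
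\end{equation}
in $\Om\times(0,T)$, $T<\infty$. The rescaled field $\rho v(\rho x,\rho^2t)$ solves the same problem in $\rho^{-1}\Om$.

Two local theorems locate the regular part of a weak solution. By the work of Scheffer \cite{Sch} and Caffarelli, Kohn and Nirenberg \cite{CKN}, the interior singular set of a suitable weak solution is null for the one-dimensional parabolic Hausdorff measure $\mathcal P^1$. By the work of Jia and \v Sver\'ak \cite{JS}, the solution is regular for a short time wherever the initial data is locally subcritical. The second theorem was extended to locally $L^3$ data by Kang, Miura and Tsai \cite{KMT} and by Barker and Prange \cite{BP}; see also \cite{KMT2} and the survey \cite{BP2}.

Partial regularity up to the boundary is due to Seregin \cite{Se1} for flat boundaries, and to Seregin, Shilkin and Solonnikov \cite{SSS} for $C^2$ boundaries. The weakest assumption we know of is that of Breit \cite{Breit}, who treats boundaries of class $W^{2-1/p,p}$, $p>15/4$; these are still $C^{1,\alpha}$. Short time regularity was proved in the half space by Albritton, Barker and Prange \cite{ABP}. These proofs control the pressure by $L^p$ estimates of $\nb^2v$ and $\nb\pi$ for the Stokes system. Such estimates fail in general Lipschitz domains, where even the resolvent bound holds only for a restricted range of $p$ \cite{Shen,Deu}.

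We ask whether the smoothness of the wall matters for either theorem. We show that it does not, and that a scale invariant form of connectedness is enough. Let $d(x)=\operatorname{dist}(x,\R^3\setminus\Om)$ and $\Om_r(x)=\Om\cap B_r(x)$. The domain $\Om$ is \emph{uniform} if there is $c_0\ge1$ such that any $x,y\in\Om$ are joined by a curve of length at most $c_0|x-y|$, each point $\xi$ of which is within arc length $c_0d(\xi)$ of one of the ends. Examples are bounded and exterior Lipschitz domains, regions above Lipschitz graphs, and snowflake domains whose boundary has dimension larger than two.

Suitable weak solutions are defined in Section \ref{S3}. They have finite energy and satisfy the local energy inequality up to $\pd\Om$. We extend $v$ by zero outside $\Om$. For $z=(x,t)\in\bOm\times[0,T]$ let $I_r=(t-r^2,t+r^2)\cap(0,T)$ and
\[
\Phi(z,r)^2=\esssup_{s\in I_r}\frac1r\int_{B_r(x)}|v(s)|^2+\frac1r\int_{I_r}\int_{B_r(x)}|\nb v|^2 .
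\]
A point $z_0\in\bOm\times(0,T]$ is \emph{regular} if $\Phi(z,r)\to0$ as $r\to0$, uniformly for $z$ in a relative neighborhood of $z_0$. Otherwise it is \emph{singular}.

The rate of decay is tied to potential flows, which the pressure can induce from far away and which may be unbounded at a corner. In a uniform domain there is $\ga_0\in(0,1]$ such that
\begin{equation}\label{neumann}
\norm{\nb h}_{L^2(\Om_r(x))}\le C(r/R)^{\frac12+\ga_0}\norm{\nb h}_{L^2(\Om_R(x))},\qquad x\in\bOm,\quad 0<r<R,
\end{equation}
whenever $h$ is harmonic in $\Om_R(x)$ with zero Neumann data on $\pd\Om$; see Lemma \ref{geom}. We fix such an exponent and put
\[
\ga_*=\ga_0\ \text{ if $\Om$ is a bounded Lipschitz domain},\qquad \ga_*=\min(\ga_0,\tfrac12)\ \text{ otherwise}.
\]
Let $H$ denote the space of solenoidal $L^2$ fields in $\Om$. Our first main result is the following.

\begin{theorem}\label{th1}
Let $\Om$ be a uniform domain.
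\begin{enumerate}
\item[(i)] For every $v_0\in H$ there is a suitable weak solution of \eqref{NS}.
\end{enumerate}
Every suitable weak solution has the following properties.
\begin{enumerate}
\item[(ii)] Its singular set $S$ is closed in $\bOm\times(0,T]$, and $\mathcal P^1(S)=0$.
\item[(iii)] Let $0<\ga<\ga_*$. Each regular point has a neighborhood in which
\[
\Phi(z,r)\le Cr^\ga,\qquad |v(x,t)|\le Cd(x)^{\ga-1}.
\]
If $\ga_*>1/2$, then $v$ is bounded near each regular point.
\item[(iv)] If $\Om$ is bounded and $0<t_0\le T$, then $\norm{\nb v(t)}_{L^2(\Om)}$ is bounded for $t$ near $t_0$ if and only if $S$ does not meet $\bOm\times\{t_0\}$.
\end{enumerate}
\end{theorem}

\noindent{\it Comments for Theorem \ref{th1}:}
\begin{enumerate}
\item At interior points our definition of regularity agrees with local boundedness. At boundary points, (iv) shows that it is the local form of being a strong solution in the sense of Leray.

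\item We have $\ga_*>1/2$ in bounded convex domains \cite{GS}, and in bounded domains that are $C^1$ or have small Lipschitz constant (flatten and reflect). The same holds in prisms over polygons, such as a channel with a step, since a wedge of angle $\omega<2\pi$ allows any $\ga_0<\min(1,\pi/\omega)$. In these domains $v$ is locally bounded off a closed $\mathcal P^1$-null subset of $\bOm\times(0,T]$. We do not know whether $v$ is bounded near regular boundary points when $\ga_*\le1/2$.

\item Part of the problem is to give a meaning to the local energy inequality. We show that every weak solution in a uniform domain has a pressure in $L^q_tL^2_x$ locally up to the boundary, for some $q>1$. This replaces the theorem of Sohr and von Wahl \cite{SvW} for smooth domains.
\end{enumerate}

Our second main result is the boundary counterpart of \cite[Theorem 1.1]{KMT}.

\begin{theorem}\label{th2}
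Let $\Om$ be a uniform domain and $0<\ga<\ga_*$. There are positive constants $\e_0,c_1,k_1,C_1$ with the following property. Let $0<\e\le\e_0$, $M\ge1$, $x_0\in\bOm$ and $T\le T_1:=c_1(\e/M)^{k_1}$. Let $v$ be a suitable weak solution in $\Om\times(0,T)$ with
\begin{equation}\label{th2-0}
\norm{v_0}_{L^3(\Om_1(x_0))}\le\e,\qquad \sup_{R\ge1}\Phi((x_0,0),R)\le M .
\end{equation}
Then all points $z=(x,t)$ of $(\bOm\cap B_{1/2}(x_0))\times(0,T]$ are regular, and in this set
\begin{gather}
\Phi(z,r)\le C_1\e\min(1,r/\sqrt t)^\ga\qquad(0<r\le\tfrac14),\label{th2-1}\\
|v(x,t)|\le\frac{C_1\e}{\sqrt t}\Big(1+\frac{\sqrt t}{d(x)}\Big)^{1-\ga}.\label{th2-2}
\end{gather}
If $\ga_*>1/2$, then $|v(x,t)|\le C_1\e/\sqrt t$ there.
\end{theorem}

\noindent{\it Comments for Theorem \ref{th2}:}
\begin{enumerate}
\item The second condition in \eqref{th2-0} always holds with $M=1+2\norm{v_0}_{L^2}$. Nothing is assumed on the pressure. On the other hand, unlike in \cite{KMT}, the solution must be defined in all of $\Om$.
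\item The first condition is used only through $\norm{v_0}_{L^2(B_r(x))}\le C\e r^{1/2}$ for $B_r(x)\subset B_1(x_0)$. Hence $L^3$ may be replaced by weak $L^3$.
\item The constants do not change when $\Om$ is dilated.
\end{enumerate}

We give two applications. The first is known in $\R^3$ and in the half space \cite{BP,ABP}.

\begin{corollary}\label{cor1}
Let $v$ be a suitable weak solution in a uniform domain, and let $(x_0,T)$ be a singular point with
\[
\sup_{r>0}\ \esssup_{\max(0,T-r^2)<t<T}\ \frac1r\int_{B_r(x_0)}|v(t)|^2<\infty .
\]
Then there is $\Lambda>0$ such that $\norm{v(t)}_{L^3(B_{\Lambda\sqrt{T-t}}(x_0))}>\e_0$ for a.e.~$t<T$.
\end{corollary}

The second is the criterion of Escauriaza, Seregin and \v Sver\'ak \cite{ESS}, which is known for flat and $C^2$ boundaries \cite{Se2,MS}.

\begin{corollary}\label{cor2}
Let $v$ be a suitable weak solution in a uniform domain $\Om$, and let $x_0\in\bOm$. Suppose that near $x_0$ the domain contains a circular cone with vertex $x_0$ and opening angle $110^\circ$. If $v\in L^\infty(T-\rho^2,T;L^3(\Om_\rho(x_0)))$ for some $\rho>0$, then $(x_0,T)$ is regular.
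\end{corollary}

The cone condition holds everywhere in a $C^1$ domain, and on the surface of any convex obstacle. It comes from the backward uniqueness theorem of \cite{LS}, and we have not been able to remove it.

\medskip

The main new tool is an estimate of the Stokes semigroup between two balls, Proposition \ref{semigroup}. Its proof uses no $L^p$ theory of the Stokes operator. Above the viscous length $|\la|^{-1/2}$, a solution of the resolvent problem is close to a potential flow, and so it inherits the decay \eqref{neumann}. Below that length, $H^1\subset L^6$ gives the decay exponent $1$. In three dimensions both exponents exceed the critical value $1/2$. By duality we then bound $\pd_tv$, and hence the pressure, by quantities that are quadratic in $v$. Borrowing regularity from a limit problem is the idea of Avellaneda and Lin \cite{AL}; it was used for stationary flows over rough walls in \cite{HPZ}. For the use of the integral equation in partial regularity see \cite{Kuk}. Propagating scaled energies from the initial time follows \cite{KMT2}.

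Sections \ref{S2} and \ref{S3} contain auxiliary facts and the definition of the solutions. Section \ref{S4} treats the Stokes system. The theorems are proved in Section \ref{S5}, except for the existence statement, which is left to the Appendix. The corollaries are proved in Section \ref{S6}.

\section{Preliminaries}\label{S2}

From now on $\Om$ is a uniform domain. Functions on $\Om$, and their gradients, are extended by zero. We write $\norm{\cdot}_s$ for the norm of $L^s(\Om)$, $(f,g)=\int f\cdot g$, and $(f)_E$ for the mean over $E$. For a bounded open set $O$, the norm of $H^{-1}(O)$ is dual to $\norm{\nb g}_{L^2}$ on $H^1_0(O)$. Let $V=\{u\in H^1_0(\Om)^3:\div u=0\}$, let $H$ be its closure in $L^2$, and let $\PP$ be the orthogonal projection onto $H$. The Stokes operator $\bA$ is the self-adjoint operator on $H$ given by the form $\norm{\nb u}_2^2$ on $V$. We call $h$ \emph{Neumann harmonic} in $\Om_R(x)$ if $(\nb h,\nb\varphi)=0$ for all $\varphi\in H^1(\Om)$ that vanish outside a compact subset of $B_R(x)$.

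\begin{lemma}\label{geom}
There are $K\in\{2,4,8,\dots\}$, $C$, and $\alpha,\ga_0\in(0,1]$, depending only on $c_0$, such that the following hold for $x\in\bOm$ and $r>0$.
\begin{enumerate}
\item[(a)] There is a domain $U$ with $\Om_r(x)\subset U\subset\Om_{Kr}(x)$ and
\[
\norm{h-(h)_U}_{L^6(U)}\le C\norm{\nb h}_{L^2(U)},\qquad \norm{h-(h)_U}_{L^2(U)}\le C\norm{\nb h}_{L^{6/5}(U)} .
\]
Every $f\in L^2(U)$ of mean zero is $\div b$ for some $b\in H^1_0(U)$ with $\norm{\nb b}_2\le C\norm f_2$.
\item[(b)] $|\{y\in\Om_r(x):d(y)<s\}|\le C(s/r)^\alpha r^3$ for all $s>0$.
\item[(c)] Neumann harmonic functions satisfy \eqref{neumann}.
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are standard. It suffices to consider $r\le\diam\Om$. Follow a curve from a point near $x$ toward a point at distance at least $r/3$ from $x$. We find $y_0\in\Om_{r/2}(x)$ with $d(y_0)\ge r/(8c_0)$. Thus $|\Om_r(x)|\ge cr^3$, and $\pd\Om$ is porous, which gives (b).

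Join each $y\in\Om_r(x)$ to $y_0$ by a curve as in the definition. Along it, $d$ is at least a fixed multiple of the arc length from $y$. So the union $U$ of the balls $B_{\min(d(\xi),r)}(\xi)$, over all points $\xi$ of these curves, is a John domain with center $y_0$ and a constant depending only on $c_0$. The Sobolev-Poincar\'e inequalities \cite{Boj} and the solvability of the divergence equation \cite{ADM} hold in John domains, with constants depending only on the John constant. This is (a).

By (a) and the volume bound, Moser's iteration applies to Neumann harmonic functions and gives a scale invariant H\"older estimate up to $\pd\Om$; see \cite{GSC}. Caccioppoli's inequality turns it into \eqref{neumann}.
\end{proof}

\begin{lemma}[pressure]\label{pressure}
(a) Suppose that, for every $R$, the distribution $\mathcal F$ belongs to $H^{-1}(\Om_R(0))$ and vanishes on the divergence free fields of $H^1_0(\Om_R(0))$. Then $\mathcal F=\nb p$ with $p\in L^2_\loc(\bOm)$, and
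\begin{equation}\label{necas}
\norm{p-(p)_{\Om_r(x)}}_{L^2(\Om_r(x))}\le C\norm{\nb p}_{H^{-1}(\Om_{Kr}(x))},\qquad x\in\bOm,\quad r>0 .
\end{equation}

(b) $H^\perp$ consists of all gradients in $L^2(\Om)$.

(c) Let $p\in L^2_\loc(\bOm)$ and $\nb p=f+\ell\div F$ in $\Om_R(x)$, where $2K\ell<R\le\infty$. Then $p=p_0+p_1$ with
\[
\ell^{-1}\norm{p_0}_{L^2(\Om_{R-2K\ell}(x))}+\norm{\nb p_1}_{L^2(\Om_{R-2K\ell}(x))}\le C\norm{|f|+|F|}_{L^2(\Om_R(x))} .
\]
\end{lemma}

\begin{proof}
(a) On $U$ define $p$ by $(p,\div b)=-\langle\mathcal F,b\rangle$, and use Lemma \ref{geom}(a). The functions obtained on nested domains $U$ differ by constants.

(b) Elements of $H^\perp$ are gradients by (a). Conversely, let $\nb h\in L^2$ and $u\in V$, and let $\phi$ be a cut-off between $B_R$ and $B_{2R}$. Then $(u,\nb(\phi(h-c)))=0$. For a suitable constant $c$ we have $|(u,(h-c)\nb\phi)|\le C\norm{\nb h}_2\norm u_{L^2(\Om\setminus B_R)}$. Letting $R\to\infty$ gives $(u,\nb h)=0$.

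(c) Cover $\bOm$ by balls $B_\ell(x_j)$ with $\ell/2$-separated centers in $\bOm$. Take a subordinate partition of unity on $\bOm$ with $|\nb\phi_j|\le C/\ell$. Let $c_j=(p)_{\Om_\ell(x_j)}$ and $p_1=\sum c_j\phi_j$. Then $p_0=\sum(p-c_j)\phi_j$ and $\nb p_1=\sum(c_j-p)\nb\phi_j$. By \eqref{necas},
\[
\norm{p-c_j}_{L^2(\Om_\ell(x_j))}\le C\ell\,\norm{|f|+|F|}_{L^2(\Om_{K\ell}(x_j))}
\]
if $B_\ell(x_j)$ meets $B_{R-2K\ell}(x)$. Square and sum over these $j$.
\end{proof}

The next lemma is a local form of the multiplier estimate in \cite{LR}.

\begin{lemma}\label{mult}
Let $0<\beta<1$. Suppose that $\zeta$ is supported in $B_R$ and $\norm\zeta_{L^2(B)}\le(\rho/R)^{\frac12+\beta}$ for all balls $B$ of radius $\rho\le R$. Then
\[
\norm{\zeta w}_{L^2(B_R)}\le CR^{-\frac12-\beta}\norm w_{L^2(B_R)}^\beta\big(\norm{\nb w}_{L^2(B_R)}+R^{-1}\norm w_{L^2(B_R)}\big)^{1-\beta}.
\]
\end{lemma}

\begin{proof}
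Let $R=1$, extend $w$ to $\R^3$, and let $w=\sum_{j\ge0}w_j$ be its Littlewood-Paley decomposition. Summing over cubes $Q$ of side $2^{-j}$ we have $\sum_Q\sup_Q|w_j|^2\le C2^{3j}\norm{w_j}_{L^2}^2$. Hence $\norm{\zeta w_j}_{L^2}\le C2^{j(1-\beta)}\min(\norm w_{L^2},2^{-j}\norm w_{H^1})$. Sum over $j$.
\end{proof}

Pairing $w\in H^1_0(\Om)$ with a cut-off multiple of itself, we get
\begin{equation}\label{interp}
\norm w_{L^2(B_r)}^2\le C\norm w_{H^{-1}(\Om_{2r})}\big(\norm{\nb w}_{L^2(B_{2r})}+r^{-1}\norm w_{L^2(B_{2r})}\big).
\end{equation}

Finally we recall an interior criterion. The boundedness of $v$ is due to Vasseur \cite[Theorem 1]{Vas}. The estimate then follows from the vorticity equation, as in Serrin \cite{Serrin}.

\begin{lemma}\label{interior}
Let $q>1$. Let $(v,\pi)$ solve the Navier-Stokes equations and satisfy the local energy inequality in $B_1\times(-1,0)$. If $X=\norm v_{L^\infty L^2}+\norm{\nb v}_{L^2L^2}$ and $\norm\pi_{L^qL^1}$ are smaller than a constant depending on $q$, then $|\nb^kv|\le C_kX$ in $B_{1/8}\times(-\frac18,0)$ for all $k\ge0$.
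\end{lemma}

\section{Suitable weak solutions}\label{S3}

A \emph{weak solution} of \eqref{NS} is a field $v\in L^\infty(0,T;H)\cap L^2(0,T;V)$, weakly continuous in $H$ on $[0,T]$, with $v(0)=v_0$ and
\[
\tfrac d{dt}(v,\varphi)+(\nb v,\nb\varphi)+(v\cdot\nb v,\varphi)=0\qquad\text{for all }\varphi\in V .
\]
The following lemma is proved in \S\ref{S5.1}.

\begin{lemma}\label{pexists}
There is $q>1$ such that every weak solution has a pressure $\pi$ which belongs to $L^q(0,T;L^2(\Om_R(0)))$ for all $R$.
\end{lemma}

\begin{definition}
A weak solution is \emph{suitable} if, for all nonnegative $\phi\in C_c^\infty(\R^3\times\R)$ and a.e.~$t\in(0,T)$,
\begin{equation}\label{LEI}
\begin{split}
&\int|v(t)|^2\phi(t)+2\int_0^t\!\!\int|\nb v|^2\phi\\
&\qquad\le\int|v_0|^2\phi(0)+\int_0^t\!\!\int|v|^2(\pd_t\phi+\Delta\phi)+(|v|^2+2\pi)\,v\cdot\nb\phi .
\end{split}
\end{equation}
\end{definition}

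Since $\int v\cdot\nb\phi=0$, we may subtract any function of time from $|v|^2+2\pi$. If \eqref{LEI} holds for those $\phi$ that vanish near $t=0$, then $v(\cdot+s)$ is suitable with data $v(s)$ for a.e.~$s$. We show in the Appendix that suitable weak solutions satisfy the strong energy inequality.

Fix $z=(x,t)\in\bOm\times[0,T]$, which we often omit from the notation. Besides $\Phi$ we use the scale invariant quantities
\begin{gather*}
A(r)=r^{-\frac12}\norm v_{L^\infty(I_r;L^2(B_r))},\qquad \de(r)=r^{-\frac12}\norm{\nb v}_{L^2(B_r\times I_r)},\\
G(r)=r^{-\frac32}\norm v_{L^2(B_r\times I_r)},\qquad m(r)=r^{-\frac12}\norm{v_0}_{L^2(B_r)}1_{\{t<r^2\}} .
\end{gather*}
Thus $\Phi^2=A^2+\de^2$. Since the energy is finite, $\Phi(r)+m(r)\le C(v)r^{-1/2}$.

\section{Stokes system in uniform domains}\label{S4}

Let $\mu=3/2$ if $\Om$ is a bounded Lipschitz domain, and $\mu=1$ otherwise, so that $\frac12+\ga_*\le\mu$. All estimates in this section are invariant under dilations of $\Om$.

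\begin{proposition}\label{semigroup}
Let $0<\ga<\ga_*$ and $0<\beta<\min(\ga_0,\frac12)$. There are $\kappa\in(0,1)$ and $C$ such that the following holds. Let $x\in\bOm$, $g\in H^1_0(\Om_r(x))^3$ with $\norm{\nb g}_2\le1$, and $\zeta(t)=e^{-t\bA}\PP g$. Put
\[
r_t=r+\sqrt t,\qquad \Gamma(t)=t^{-1}\min(1,t/r^2)^\kappa,\qquad S_R(t)=\{y:R/2\le|y-x|+r_t<R\}.
\]
Then for all $t,R>0$ and all balls $B$ of radius $\rho\le R$,
\[
\norm{\zeta(t)}_{L^2(B\cap S_R(t))}+\frac{\norm{\zeta'(t)}_{L^2(B\cap S_R(t))}}{\Gamma(t)}\le Cr\Big(\frac r{r_t}\Big)^\mu\Big(\frac{r_t}R\Big)^{\frac12+\ga}\Big(\frac\rho R\Big)^{\frac12+\beta}.
\]
\end{proposition}

We first study the resolvent. For $\la\ne0$ with $|\arg\la|\le3\pi/4$, put
\[
\ell=|\la|^{-1/2},\qquad \norm u_{\la,E}^2=\int_E|u|^2+\ell^2|\nb u|^2,\qquad T_\la=\la(\la+\bA)^{-1}\PP .
\]
Let $f,F\in L^2$. By the Lax-Milgram lemma and Lemma \ref{pressure}, the system
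\begin{equation}\label{res}
u-\la^{-1}\Delta u+\nb p=f+\ell\div F,\qquad u\in V,\quad p\in L^2_\loc(\bOm),
\end{equation}
has a unique solution $u$, and
\begin{equation}\label{res-en}
\norm u_{\la,\Om}\le C(\norm f_2+\norm F_2).
\end{equation}
If $F=0$, then $u=T_\la f$. The first lemma says that the boundary layer carries little energy.

\begin{lemma}[boundary layer]\label{layer}
There is $\sigma\in(0,1)$ such that, if $g\in H^1(\Om)^3$ vanishes outside $B_r(x)$, $x\in\bOm$, $\norm g_6+\norm{\nb g}_2\le1$ and $\ell\le r$, then
\[
\norm{T_\la g-\PP g}_2+\ell\norm{\nb T_\la g}_2\le Cr(\ell/r)^\sigma .
\]
\end{lemma}

\begin{proof}
We may assume $r=1$. Write $f=\PP g=g-\nb h$.

{\bf Step 1.} We claim that
\begin{equation}\label{thin}
\norm f_{L^2(\{d<2\ell\})}\le C\ell^\sigma .
\end{equation}
If $k\in L^2$ vanishes in $B_R(x)$, $R\ge1$, then $\PP k$ is the gradient of a Neumann harmonic function in $\Om_R(x)$. So $|(f,k)|=|(g,\PP k)|\le CR^{-1/2}\norm k_2$ by \eqref{neumann}. That is, $\norm f_{L^2(\Om\setminus B_R(x))}\le CR^{-1/2}$.

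Next, $(\nb h,\nb\varphi)=(g,\nb\varphi)$ for all $\varphi\in H^1(\Om)$. Take $\varphi=\phi^2(h-c)$ with a cut-off $\phi$, and use Lemma \ref{geom}(a). For all balls centered in $\bOm$ we get
\[
\norm{\nb h}_{L^2(B_s)}\le Cs^{-1}\norm{\nb h}_{L^{6/5}(B_{2Ks})}+C\norm g_{L^2(B_{2s})} .
\]
With larger dilation factors this holds for all balls in $\R^3$. Gehring's lemma \cite[Ch.~V]{Gia}, applied on balls of radius tending to infinity, gives $\norm f_\nu\le C\norm g_\nu\le C$ for some $\nu\in(2,6)$. By Lemma \ref{geom}(b),
\[
\norm f_{L^2(\{d<2\ell\})}\le C(\ell^\alpha R^3)^{\frac12-\frac1\nu}+CR^{-\frac12}.
\]
The choice $R=\ell^{-\alpha/6}$ proves \eqref{thin}.

{\bf Step 2.} Let $u=T_\la g$ and $J^2=\norm{u-f}_2^2+\ell^2\norm{\nb u}_2^2$. Then $J^2$ is the integral of $(\xi^2+|\la|\xi)/|\la+\xi|^2$ against the spectral measure of $f$. Since $|\la+\xi|\ge c(|\la|+\xi)$ for $\xi\ge0$, we may assume $\la>0$. In that case $\norm u_2^2+\ell^2\norm{\nb u}_2^2=(f,u)$, and hence $J^2=(f-u,f)$. By Lemma \ref{pressure}(c),
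\[
f-u=-\ell^2\Delta u+\nb p_0+\nb p_1,\qquad \ell^{-1}\norm{p_0}_2+\norm{\nb p_1}_2\le CJ .
\]
Let $\chi=\min(1,(d/\ell-1)_+)$. We have $\div(\chi f)=f\cdot\nb\chi$ and $\curl(\chi f)=\chi\curl g+\nb\chi\times f$ in $\R^3$. So $\chi f\in H^1_0(\Om)$, and $\ell\norm{\nb(\chi f)}_2\le C\ell^\sigma$ by \eqref{thin}. Testing with $\chi f$ and using $(\nb p_1,f)=0$, we obtain
\[
J^2=(f-u-\nb p_1,(1-\chi)f)+\ell^2(\nb u,\nb(\chi f))-(p_0,f\cdot\nb\chi)\le CJ\ell^\sigma .\qedhere
\]
\end{proof}

\begin{lemma}[large scales]\label{large}
Let $0<a<\frac12+\ga_0$ and $x\in\bOm$. If $u$ solves \eqref{res} and $f,F$ vanish in $B_R(x)$, then
\[
\norm u_{\la,B_r(x)}\le C(r/R)^a\norm u_{\la,B_R(x)}\qquad\text{for }\ell\le r\le R .
\]
\end{lemma}

\begin{proof}
All balls are centered at $x$. Let $s=1/(4K)$. We first show that, if $R=1$ and $\ell,\theta\le s$, then
\begin{equation}\label{onestep}
\norm u_{\la,B_\theta}\le C_2(\theta^{\frac12+\ga_0}+\ell^\sigma)\norm u_{\la,B_1}.
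\end{equation}
Assume $\norm u_{\la,B_1}=1$. Take $U$ from Lemma \ref{geom} with $\Om_{2s}\subset U\subset\Om_{1/2}$. By Lemma \ref{pressure}(c), after adding a constant to $p$, we have $p=p_0+p_1$ with
\[
\ell^{-1}\norm{p_0}_{L^2(U)}+\norm{\nb p_1}_{L^2(U)}+\norm{p_1}_{L^6(U)}\le C .
\]
Let $\phi\in C_c^\infty(B_{2s})$ equal $1$ on $B_s$. Choose $b\in H^1_0(U)$ with $\div b=u\cdot\nb\phi$ and $\norm{\nb b}_2\le C$. Then $w=\phi u-b$ belongs to $V$. With $g=p_1\nb\phi-b$ it solves
\[
w-\la^{-1}\Delta w+\nb(\phi p)=g+p_0\nb\phi+\la^{-1}(\Delta b-2\nb\phi\cdot\nb u-u\Delta\phi).
\]
The terms after $g$ have the form $\tilde f+\ell\div\tilde F$ with $\norm{\tilde f}_2+\norm{\tilde F}_2\le C\ell$. Hence $\norm{w-T_\la g}_{\la,\Om}\le C\ell$ by \eqref{res-en}. Lemma \ref{layer} now gives
\[
\norm{w-\PP g}_2+\ell\norm{\nb w}_2\le C\ell^\sigma .
\]
Write $\PP g=g-\nb h$, so that $\norm{\nb h}_2\le C$. In $\Om_s$ we have $g=-b$ and $\div b=0$. As $b\in H^1_0(\Om)$, the function $h$ is Neumann harmonic in $\Om_s$. Moreover $w-\PP g=u+\nb h$ there. Thus
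\[
\norm{u+\nb h}_{L^2(\Om_s)}+\ell\norm{\nb u}_{L^2(\Om_s)}\le C\ell^\sigma,
\]
and \eqref{onestep} follows from \eqref{neumann}.

Fix $\theta\le s$, and then $\ell_0\le s$, so that $C_2(\theta^{\frac12+\ga_0}+\ell_0^\sigma)\le\theta^a$. By scaling, $\norm u_{\la,B_{\theta\rho}}\le\theta^a\norm u_{\la,B_\rho}$ whenever $\ell/\ell_0\le\rho\le R$. Iteration proves the lemma.
\end{proof}

\begin{lemma}[small scales]\label{small}
If $u$ solves \eqref{res}, $x\in\bOm$ and $F=0$ in $B_\ell(x)$, then
\[
\norm u_{L^2(B_r(x))}\le C(r/\ell)^\mu X\quad\text{for }r\le\ell,\qquad X=\norm u_{\la,B_\ell(x)}+\norm f_{L^2(B_\ell(x))} .
\]
\end{lemma}

\begin{proof}
For $\mu=1$ this follows from the H\"older and Sobolev inequalities in $B_\ell(x)$.

Let $\Om$ be a bounded Lipschitz domain. By \cite{BS} (see also \cite{MW}) there is $s\in(3,6)$ such that a solution $w\in H^1_0(\Om)$ of $-\Delta w+\nb P=\mathcal F$ satisfies $\norm{\nb w}_s\le C(\norm{\mathcal F}_{W^{-1,s}}+\norm{\div w}_s)$. By \eqref{necas} we may assume $\norm p_{L^2(\Om_{\ell/K})}\le C\ell X$. Take $w=\phi u$ and $P=\la\phi p$, where $\phi$ is a cut-off between $B_{\ell/2K}$ and $B_{\ell/K}$. Then $\mathcal F$ and $\div w$ are supported in $B_\ell$, and $\norm{\mathcal F}_2+\norm{\div w}_6\le C\ell^{-2}X$. Hence $\norm{\nb w}_s\le C\ell^{\frac3s-\frac52}X$. Morrey's inequality gives $\norm w_\infty\le C\ell^{-3/2}X$, as required.
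\end{proof}

\begin{proof}[Proof of Proposition \ref{semigroup}]
Let $a=\frac12+\ga<\mu$ and $a'=\frac12+\beta<1$. Note that $\norm g_6\le C$ and $\norm g_2\le Cr$. Suppose that $u$ solves \eqref{res} with data vanishing in $B_s(y)$, where $y\in\bOm$ and $s\ge\max(\rho,\ell)$. Then Lemmas \ref{large} and \ref{small} give
\begin{equation}\label{both}
\norm u_{L^2(B_\rho(y))}\le C\min\Big\{\Big(\frac\rho{\rho+\ell}\Big)^\mu\Big(\frac{\rho+\ell}s\Big)^a,\ \Big(\frac\rho s\Big)^{a'}\Big\}\norm u_{\la,B_s(y)} .
\end{equation}

{\bf Step 1.} Resolvent bounds. We claim that, for any ball $B$ of any radius $\rho$,
\begin{align}
\norm{T_\la g}_2&\le Cr\Big(\frac r{r+\ell}\Big)^\mu,\label{R1}\\
\norm{T_\la g}_{L^2(B\setminus B_R(x))}&\le Cr\Big(\frac r{r+\ell}\Big)^\mu\Big(\frac{r+\ell}R\Big)^a\Big(\frac\rho R\Big)^{a'}\quad\text{if }R\ge2(r+\ell),\label{R2}\\
\norm{T_\la g}_{L^2(B)}&\le Cr(\rho/r)^{a'}.\label{R3}
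\end{align}
If $u$ solves \eqref{res}, then by symmetry
\[
(T_\la g,f)-\ell(\nb T_\la g,F)=(g,u).
\]
Taking $F=0$ and using Lemma \ref{small} and \eqref{res-en}, we get \eqref{R1}. Taking $f,F$ that vanish in $B_{R/2}(x)$ and using the first bound in \eqref{both}, we get
\[
\norm{T_\la g}_{\la,\Om\setminus B_{R/2}(x)}\le Cr\Big(\frac r{r+\ell}\Big)^\mu\Big(\frac{r+\ell}R\Big)^a .
\]
This gives \eqref{R2} for $\rho\ge R/4$. If $\rho<R/4$, we may replace $B$ by $B_{2\rho}(y)$ with $y\in\Om\setminus B_R(x)$. The ball $B_{R/2}(y)$ is disjoint from $B_{R/2}(x)$, so \eqref{R2} follows from the second bound in \eqref{both}.

For \eqref{R3} we may assume $B=B_\rho(y)$ with $y\in\Om$. Let $s_j=2^j\max(\rho,\ell)$. Split $g$ into its restrictions $g_0$ to $B_{s_0}(y)$ and $g_j$ to $B_{s_j}(y)\setminus B_{s_{j-1}}(y)$. Then $\norm{g_j}_2\le C\min(s_j,r)$. Using Lemma \ref{small} or \eqref{res-en} for $g_0$, and \eqref{both} for the others, we get
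\[
\norm{T_\la g}_{L^2(B)}\le C\sum_{j\ge0}(\rho/s_j)^{a'}\min(s_j,r)\le C\rho^{a'}r^{1-a'} .
\]

{\bf Step 2.} The estimate with $1/t$ in place of $\Gamma(t)$. Let $\zeta_0=\zeta(t)$ and $\zeta_1=t\zeta'(t)$. Then
\[
\zeta_k=\frac1{2\pi i}\int e^{t\la}(t\la)^k\,T_\la g\,\frac{d\la}\la ,
\]
where the contour is the boundary of $\{|\la|\ge1/t,\ |\arg\la|\le3\pi/4\}$. On it $r+\ell\le r_t\le|t\la|^{1/2}(r+\ell)$, and the exponential absorbs all powers of $|t\la|$. So \eqref{R1}--\eqref{R3} hold for $\zeta_k$, with $r_t$ in place of $r+\ell$.

If $R\le r_t$, the set $S_R(t)$ is empty. If $R>8r_t$, it lies outside $B_{R/4}(x)$, and \eqref{R2} applies. Let $r_t<R\le8r_t$. If $t\le r^2$, use \eqref{R3}. If $t>r^2$, then \eqref{R1} and the spectral theorem give
\[
\norm{\zeta_k}_{L^2(B)}\le C\rho\norm{\nb\zeta_k}_2\le C\frac\rho{\sqrt t}\norm{\zeta(t/2)}_2\le Cr\Big(\frac r{r_t}\Big)^\mu\frac\rho R .
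\]

{\bf Step 3.} The gain for $t\le r^2$. We have $-\zeta_1=(1+t\bA)e^{-t\bA}(\PP g-T_{1/t}g)$. Hence $\norm{\zeta_1}_2\le Cr(t/r^2)^{\sigma/2}$ by Lemma \ref{layer}. For small $\theta>0$, Step 2 also holds with the exponents $a/(1-\theta)$ and $a'/(1-\theta)$. The geometric mean of the two bounds, with weights $\theta$ and $1-\theta$, is the claim with $\kappa=\theta\sigma/2$.
\end{proof}

\section{Local analysis for the Navier-Stokes equations}\label{S5}

Fix $0<\ga<\ga_1<\ga_*$ and $0<\beta<\min(\ga_0,\frac12)$. If $\ga_*>1/2$, we may and do take $\ga>1/2$ and $\beta>1-\ga_1$. Let $\kappa$ be given by Proposition \ref{semigroup} for the pair $(\ga_1,\beta)$. Choose
\[
1<q<\min\Big(\frac1{1-\kappa},\frac2{2-\beta}\Big)<\frac43,\qquad q'=\frac q{q-1},\qquad L=2K .
\]
Define
\begin{align*}
W(r)&=r^{-\frac32}\norm v_{L^\infty(I_r;H^{-1}(\Om_r))}+r^{\frac12-\frac2q}\norm{\pd_tv}_{L^q(I_r;H^{-1}(\Om_r))},\\
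P(r)&=r^{\frac12-\frac2q}\norm{\pi-(\pi)_{\Om_r}}_{L^q(I_r;L^2(\Om_r))},\\
N(r)&=A(r)^\beta\Phi(r)^{1-\beta}\de(r).
\end{align*}

\subsection{Decay estimates}\label{S5.1}

\begin{lemma}\label{Wlemma}
For every weak solution, every center $z$ and every $r>0$,
\begin{equation}\label{West}
W(r)\le C\sum_{j\ge1}2^{-j\ga_1}(m+N)(2^jr).
\end{equation}
\end{lemma}

\begin{proof}
Let $g$ and $\zeta$ be as in Proposition \ref{semigroup}, and let $F=v\cdot\nb v$. Since $\pd_tv\in L^{4/3}(0,T;V')$, we may use $\zeta(\tau-s+\eta)$, $\eta>0$, as a test function. This gives
\begin{equation}\label{duhamel}
(v(\tau),\zeta(\eta))=(v_0,\zeta(\tau+\eta))-\int_0^\tau(F(s),\zeta(\tau-s+\eta))\,ds .
\end{equation}
The derivative of the right side in $\tau$ is
\[
(v_0,\zeta'(\tau+\eta))-(F(\tau),\zeta(\eta))-\int_0^\tau(F(s),\zeta'(\tau-s+\eta))\,ds .
\]
For $0<s<T$ put
\[
n_R(s)=R^{-1-\beta}\norm v_{L^2(B_R)}^\beta\big(\norm{\nb v}_{L^2(B_R)}+R^{-1}\norm v_{L^2(B_R)}\big)^{1-\beta}\norm{\nb v}_{L^2(B_R)},
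\]
and let $n_R=0$ at other times. By H\"older's inequality,
\begin{equation}\label{nR}
\norm{n_R}_{L^\nu(I_{2R})}\le CR^{\frac2\nu-2}N(2R),\qquad 1\le\nu\le\tfrac2{2-\beta}.
\end{equation}
For each $\vartheta>0$, the sets $S_R(\vartheta)\subset B_R$ with $R=2^jr$, $j\ge1$, form a partition of $\R^3$. They are empty unless $\vartheta<R^2$. Proposition \ref{semigroup} and Lemma \ref{mult} give
\begin{equation}\label{piece}
\int_{S_R(\vartheta)}|F(s)|\Big(|\zeta(\vartheta)|+\frac{|\zeta'(\vartheta)|}{\Gamma(\vartheta)}\Big)\le Cr\Big(\frac r{r_\vartheta}\Big)^\mu\Big(\frac{r_\vartheta}R\Big)^{\frac12+\ga_1}R^{\frac12}n_R(s).
\end{equation}
The same holds with $v_0$ in place of $F(s)$ and $m_R=R^{-1/2}\norm{v_0}_{L^2(B_R)}$ in place of $n_R(s)$. The factor in front of $n_R$ is at most $Cr^{3/2}(r/R)^{\ga_1}$. Since $\Gamma$ is decreasing, we obtain
\begin{align*}
|(v(\tau),\zeta(\eta))|&\le Cr^{\frac32}\sum_R\Big(\frac rR\Big)^{\ga_1}\Big[m_R1_{\{\tau<R^2\}}+\int_{\tau-R^2}^\tau n_R\Big],\\
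\Big|\frac d{d\tau}(v(\tau),\zeta(\eta))\Big|&\le Cr^{\frac32}\sum_R\Big(\frac rR\Big)^{\ga_1}\Big[m_R\Gamma(\tau)1_{\{\tau<R^2\}}+n_R(\tau)+\int_{\tau-R^2}^\tau\Gamma(\tau-s)n_R(s)\,ds\Big].
\end{align*}
The right sides do not depend on $g$ or $\eta$. Integrate the second bound over an interval, let $\eta\to0$, and take the supremum over $g$. We see that $v$ is absolutely continuous with values in $H^{-1}(\Om_r)$. The right sides bound the norms of $v(\tau)$ and $\pd_tv(\tau)$ in that space.

For $\tau\in I_r$ the integrals involve only times in $I_{2R}$, and $m_R1_{\{\tau<R^2\}}\le2m(2R)$. By the choice of $q$ we have $\norm\Gamma_{L^q(0,\infty)}=Cr^{\frac2q-2}$. Now \eqref{West} follows from Young's inequality and \eqref{nR} with $\nu=1$ and $\nu=q$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{pexists}]
The sum in \eqref{West} is finite for every $r$. So Lemma \ref{pressure}(a) applies to $\Delta v-v\cdot\nb v-\pd_tv$ at a.e.~time, and
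\begin{equation}\label{ppoint}
\norm{\pi-(\pi)_{\Om_r}}_{L^2(\Om_r)}\le C\norm{\pd_tv}_{H^{-1}(\Om_{Kr})}+C\big(1+\norm v_{L^3(B_{Kr})}\big)\norm{\nb v}_{L^2(B_{Kr})} .
\end{equation}
Since $q<4/3$, interpolation gives
\begin{equation}\label{Pest}
P(r)\le C(W+\de+\de\Phi)(Kr),
\end{equation}
which is finite.
\end{proof}

From now on $v$ is suitable.

\begin{lemma}[Decay estimate]\label{decay}
For every $\eta\in(0,1)$ there is $C_\eta$ such that, for all $z$ and $r$,
\begin{equation}\label{main}
\Phi(r)\le\eta\,\Phi(Lr)+C_\eta\sum_{j\ge1}2^{-j\ga_1}(m+\de\Phi)(2^jr).
\end{equation}
\end{lemma}

\begin{proof}
In \eqref{LEI} take a cut-off between the cylinders of radii $r$ and $2r$ centered at $z$. Estimate the pressure by \eqref{ppoint}. For the cubic term use
\[
\norm{|v|^2-(|v|^2)_{B_{2r}}}_{L^{3/2}(B_{2r})}\le C\norm v_{L^2(B_{2r})}\norm{\nb v}_{L^2(B_{2r})}.
\]
Both nonlinear terms are then bounded by the time integral of $\norm v_{L^2}\norm v_{L^3}\norm{\nb v}_{L^2}$, with norms taken over $B_{Lr}$. Interpolating the $L^3$ norm, we get
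\begin{equation}\label{energy}
\Phi(r)^2\le CG(2r)^2+CG(2r)\de(Lr)+C\big(m^2+AW+A^{\frac32}\Phi^{\frac12}\de\big)(Lr).
\end{equation}
By \eqref{interp}, $G(2r)^2\le C(W\Phi)(Lr)$. Young's inequality now gives
\[
\Phi(r)\le\eta\,\Phi(Lr)+C_\eta(m+W+\de\Phi)(Lr).
\]
Insert \eqref{West} and use $N\le\de\Phi$.
\end{proof}

\begin{lemma}\label{iteration}
There are $\e_1,C_*>0$ such that the following holds. Let $r_k=2^{-k}r_0$, and let $e_k>0$ satisfy $2^{-\ga}e_k\le e_{k+1}\le e_k$. Suppose that
\begin{equation}\label{hyp}
\Phi(Lr_0)+\sum_{j\ge1}2^{-j\ga_1}\Phi(2^jr_0)^2\le e_0,\qquad \sum_{j\ge1}2^{-j\ga_1}m(2^jr_k)\le e_k\quad(k\ge0).
\end{equation}
Suppose also that either $\de(r_k)\le\e_1$ for all $k$, or $C_*e_0\le\e_1$. Then $\Phi(r_k)\le C_*e_k$ for all $k\ge0$.
\end{lemma}

\begin{proof}
Take $\eta=1/(4L^2)$ and $C_*=\max(L,4C_\eta)$. Choose $\e_1$ with $C_\eta\e_1\sum_{j\ge1}2^{-j(\ga_1-\ga)}\le1/4$. The claim holds for $k=0$, since $\Phi(r)\le L^{1/2}e_0$ for $r_0\le r\le Lr_0$. Assume it for all $i<k$. In either case $\de(r_i)\le\e_1$ for $i<k$. Also $e_{k-j}\le2^{j\ga}e_k$, and hence $\Phi(Lr_k)\le L^2C_*e_k$. By \eqref{main},
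\[
\Phi(r_k)\le\tfrac14C_*e_k+C_\eta\Big(e_k+\e_1\sum_{j=1}^k2^{-j\ga_1}C_*e_{k-j}+2^{-k\ga_1}e_0\Big)\le\big(\tfrac12C_*+2C_\eta\big)e_k .
\]
This is at most $C_*e_k$.
\end{proof}

\subsection{Regularity criterion}

Let
\[
\cE(z,r)=\sum_{j\ge0}2^{-j\ga_1}(m+\Phi^2)(z,2^jr).
\]

\begin{lemma}[Regularity criterion]\label{criterion}
There are $\e_2,c>0$ with the following property. If $z_0=(x_0,t_0)$, $\rho^2\le t_0$ and $\cE(z_0,\rho)\le\e_2$, then $z_0$ is regular, and $\Phi(z,r)\le C(r/\rho)^\ga$ for $z$ near $z_0$ and $r\le c\rho$. If also $\rho\le d(x_0)$, then
\begin{equation}\label{ptwise}
|\nb^kv|\le C_k\rho^{-1-k}\Phi(z_0,\rho)\quad\text{in }B_{c\rho}(x_0)\times(t_0-c\rho^2,t_0).
\end{equation}
\end{lemma}

\begin{proof}
Let $r_0=\rho/(2L)$, $|x-x_0|<r_0$ and $|t-t_0|<r_0^2$. For $R\ge r_0$ we have $\Phi(z,R)\le2\Phi(z_0,2R)$ and $m(z,R)\le2m(z_0,2R)$. For $R\le r_0$ we have $m(z,R)=0$. So \eqref{hyp} holds at $z$ with $e_k=C\e_2^{1/2}2^{-k\ga}$, and Lemma \ref{iteration} applies if $\e_2$ is small.

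By \eqref{West} and \eqref{Pest}, $(\Phi+P)(z_0,\rho/K)\le C\e_2^{1/2}$. Thus \eqref{ptwise} follows from Lemma \ref{interior}.
\end{proof}

\begin{lemma}\label{bounded}
If $\ga_*>1/2$, then for all $t\in(0,T]$ and a.e.~$x\in\Om$, with $z=(x,t)$,
\begin{equation}\label{sup}
|v(x,t)|\le C\sum_{R\in2^{\mathbb Z}}\Big[\frac1{\sqrt t}\Big(\frac{\sqrt t}R\Big)^{\ga_1}m(z,R)+\frac{\Phi(z,R)^2}R\Big].
\end{equation}
\end{lemma}

\begin{proof}
Here $\mu=3/2$. Let $x$ be a Lebesgue point of $v(t)$. Take $g=r^{-1/2}\varphi((\cdot-x)/r)$, where $\varphi\in C_c^\infty(B_1)^3$, $\norm{\nb\varphi}_{L^2}=1$, and $r\in2^{\mathbb Z}$ is small. The right side of \eqref{piece} is at most $Cr^{5/2}\vartheta^{(\ga_1-1)/2}R^{-\ga_1}n_R(s)$. Multiply \eqref{duhamel} by $r^{-5/2}$, let $\eta\to0$, and then let $r\to0$. We get
\[
|v(x,t)|\le C\sum_RR^{-\ga_1}\Big[t^{\frac{\ga_1-1}2}m(R)+\int_{t-R^2}^t(t-s)^{\frac{\ga_1-1}2}n_R(s)\,ds\Big].
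\]
Since $\beta+\ga_1>1$, the kernel has norm $CR^{\ga_1-1+\beta}$ in $L^{2/\beta}(0,R^2)$. By \eqref{nR} with $\nu=2/(2-\beta)$, the integral is at most $CR^{\ga_1-1}\Phi(2R)^2$.
\end{proof}

\subsection{Proof of Theorem \ref{th1}}

Part (i) is proved in the Appendix.

(ii) Suppose that $t_0>0$ and
\begin{equation}\label{limsup}
\limsup_{r\to0}\de(z_0,r)<\e_1 .
\end{equation}
Choose $r_0\le\sqrt{t_0}$ with $\de(z_0,r)\le\e_1$ for $r\le r_0$. Then \eqref{hyp} holds with $e_k=e_02^{-k\ga}$ for some large $e_0$. By Lemma \ref{iteration}, $\Phi(z_0,r)\to0$ as $r\to0$. Now $m$ and $\Phi$ are bounded functions of $r$, so $\cE(z_0,\rho)\to0$ by dominated convergence. By Lemma \ref{criterion}, $z_0$ is regular.

Thus $\limsup_{r\to0}\de(z,r)\ge\e_1$ on $S$. Since $\nb v\in L^2(\R^3\times(0,T))$, the covering argument of \cite[\S6]{CKN} gives $\mathcal P^1(S)=0$. The regular set is relatively open by definition.

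(iii) A regular point satisfies \eqref{limsup}. By the above, $\Phi(z,r)\le Cr^\ga$ near it. Hence $\cE(z,\rho)\le\e_2$ for all $z$ in a neighborhood and all $\rho$ up to some $\rho_0>0$. Apply \eqref{ptwise} with $\rho=\min(d(x),\rho_0)$ to get $|v|\le Cd^{\ga-1}$. If $\ga_*>1/2$, then $\Phi(z,R)^2\le C\min(R^{2\ga},R^{-1})$ with $2\ga>1$. So the sum in \eqref{sup} is bounded.

(iv) If $\norm{\nb v(t)}_2$ is bounded near $t_0$, then $\Phi(z,r)\le Cr^{1/2}$ near $\bOm\times\{t_0\}$.

Conversely, suppose that this set contains no singular point. By (iii) and compactness, $\norm{v(t)}_{L^2(B_r(x))}\le Cr^{\frac12+\ga}$ for all $x$ and $r$, and all $t$ in a relatively open interval $I\ni t_0$. Lemma \ref{mult} gives $\norm{|v||w|}_2\le C\norm w_2^\ga\norm{\nb w}_2^{1-\ga}$ for $w\in V$. In particular $\pd_tv\in L^2(I;V')$. So we may test the equation of $w=v(\cdot+h)-v$ with $w$, and obtain
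\[
\tfrac d{dt}\norm w_2^2+\norm{\nb w}_2^2\le C\norm w_2^2 .
\]
Let $\theta(t)$ be a cut-off that vanishes at the left end of $I$ and equals $1$ near $t_0$. Multiply by $\theta^2$ and use $\norm w_2^2\le C\norm{\nb w}_2\norm w_{V'}$. We get
\[
\int\theta^2\norm{\nb w}_2^2\,dt\le C\int\norm w_{V'}^2\,dt\le Ch^2 .
\]
Hence $\pd_tv\in L^2_tV$ near $t_0$, and $v$ is continuous in $V$ there.\qed

\subsection{Proof of Theorem \ref{th2}}

Put $r_0=(\e/M^2)^{1/\ga_1}/(4L)$. Choose $c_1$ and $k_1$ so that $T_1\le(\e^2r_0^3M^{-3})^{q'}$. In particular $T\le r_0^2$. Fix $z=(x,t)$ as in the theorem. By \eqref{th2-0}, H\"older's inequality and the weak continuity of $v$,
\[
m(R)\le C\e\quad(R\le\tfrac12),\qquad m(R)+\Phi(R)\le CM\quad(R\ge\tfrac14).
\]
By \eqref{West} and \eqref{Pest}, $P(1)\le CM^2$.

Let $r_0\le R\le1/4$. Use \eqref{LEI} with a cut-off between $B_R$ and $B_{2R}$ that is independent of time on $[0,T]$. This gives
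\begin{align*}
R\,\Phi(R)^2&\le CR\e^2+\frac C{R^2}\int_0^T\Big(\norm v_{L^2(B_1)}^2+\norm v_{L^3(B_1)}^3+\norm{\pi-(\pi)_{\Om_1}}_{L^2(\Om_1)}\norm v_{L^2(B_1)}\Big)\\
&\le CR\e^2+CR^{-2}M^3T^{1/q'} .
\end{align*}
Thus $\Phi(R)\le C\e$ for these $R$. Since $M^2r_0^{\ga_1}\le\e$, the first expression in \eqref{hyp} is at most $C\e$. Since $m(R)=0$ for $R\le\sqrt t$, the second is at most
\[
C\e\min(1,r_k/\sqrt t)^{\ga_1}+CMr_k^{\ga_1}\le C\e\min(1,r_k/\sqrt t)^{\ga_1}.
\]
Here we used $r_0\ge\sqrt t$. So \eqref{hyp} holds with $e_k=C\e\min(1,r_k/\sqrt t)^\ga$. If $\e_0$ is small, Lemma \ref{iteration} gives \eqref{th2-1}. Hence all these points are regular.

For $\rho=\min(d(x),\sqrt t)$ we now have $\cE(z,\rho)\le C\e\le\e_2$. So \eqref{ptwise} and \eqref{th2-1} give \eqref{th2-2}. If $\ga_*>1/2$, insert \eqref{th2-1} in \eqref{sup}. As $2\ga>1$, we get
\[
|v(x,t)|\le Ct^{-1/2}(\e+Mt^{\ga_1/2}+\e^2)+CM^2\le C\e\,t^{-1/2}.
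\]
This completes the proof.\qed

\section{Solutions bounded in critical norms}\label{S6}

\begin{lemma}\label{typeI}
Let $v$ be suitable, $z=(x,t)$, $t\ge T/2$, and $\sup_rA(z,r)\le M_0$. Then $m$, $\Phi$, $W$ and $P$ are bounded for $0<r<\infty$, by a constant depending only on $M_0$, $T$, $\norm{v_0}_2$ and $\Om$.
\end{lemma}

\begin{proof}
We have $m\le(T/2)^{-1/4}\norm{v_0}_2$ and $G\le2M_0$. Fix $r$, and let $Y=\sup_{R\ge r}\Phi(R)$, which is finite. By \eqref{West}, $W(R)\le C(1+Y^{2-\beta})$ for $R\ge r$. Then \eqref{energy} gives $Y^2\le C(1+Y^{2-\beta}+Y^{3/2})$. So $Y$ is bounded independently of $r$. The bound for $P$ follows from \eqref{Pest}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By Lemma \ref{typeI}, $M=1+\sup_r\Phi((x_0,T),r)$ is finite. Let $T_1\le1$ be given by Theorem \ref{th2} with $\e=\e_0$, and let $\Lambda=T_1^{-1/2}$. For a.e.~$t$, the solution restarted at time $t$ is suitable. Rescale it by $\rho=\Lambda\sqrt{T-t}$. It is then defined on $(0,T_1)$, satisfies the second condition in \eqref{th2-0}, and is singular at the center at time $T_1$. So the first condition fails.
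\end{proof}

We recall the backward uniqueness theorem of Li and \v Sver\'ak \cite{LS}. Let $\mathcal O$ be a circular cone of opening angle larger than $2\arccos(1/\sqrt3)\approx109.5^\circ$. If $\omega$ is bounded, $|\pd_t\omega-\Delta\omega|\le C(|\omega|+|\nb\omega|)$ in $\mathcal O\times(-1,0)$, and $\omega(0)=0$, then $\omega=0$. Its proof by Carleman estimates applies equally to vector valued $\omega$.

\begin{proof}[Proof of Corollary \ref{cor2}]
We follow the blow-up scheme of \cite{ESS}.

{\bf Step 1.} Lemma \ref{typeI} applies uniformly for $z$ near $z_0=(x_0,T)$. In \eqref{LEI}, bound the pressure term by the norms of $\pi$ in $L^qL^2$ and of $v$ in $L^{q'}L^2$. Bound the cubic term by interpolation between $L^2$ and $L^{10/3}$. This gives $\Phi(z,r)^2\le CG(z,2r)^{2/q'}$ for $4r^2\le t$. Hence, for $J\ge2$ and $s^2\le t$,
\[
\cE(z,s/J)\le C\big(J^{3/2}G(z,s)\big)^{2/q'}+CJ^{-\ga_1}.
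\]
So there are $J$ and $\e_3>0$ such that, for $z$ near $z_0$ and $s^2\le t$,
\begin{equation}\label{Gsmall}
G(z,s)<\e_3\quad\Longrightarrow\quad\cE(z,s/J)\le\e_2 .
\end{equation}

{\bf Step 2.} Let $r_k\to0$, $v_k(y,\tau)=r_kv(x_0+r_ky,T+r_k^2\tau)$, and $\Om^k=(\Om-x_0)/r_k$. The fields $v_k$ are locally bounded in $L^\infty L^2\cap L^2H^1$ on $\R^3\times(-\infty,0]$. Their time derivatives are bounded in $L^q(-R^2,0;H^{-1}(\Om^k\cap B_R))$ for each $R$. By \eqref{interp}, applied to time differences, and the Kolmogorov-Riesz theorem, a subsequence converges in $L^2_\loc$ to a divergence free field $u\in L^\infty(-\infty,0;L^3(\R^3))$.

Let $d_k$ be the distance function of $\Om^k$. We may assume that $\min(d_k,2)\to\bar d$ locally uniformly. The open set $D=\{\bar d>0\}$ is connected, because the $\Om^k$ are uniform with the same constant. It contains an infinite cone of angle $110^\circ$. By Lemma \ref{geom}(b), $u=0$ a.e.~outside $D$. In $D$ the field $u$ solves the Navier-Stokes equations. Since $v(T)$ is in $L^3$ near $x_0$, we have $v_k(0)\to0$ in $L^3_\loc$. The bound on $\pd_\tau v_k$ then shows that $u(\tau)\to0$ in $\mathcal D'(D)$ as $\tau\to0$.

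{\bf Step 3.} As $u\in L^3(\R^3\times(-2,0))$, the quantity $G((y,\tau),1)$ computed for $u$ is below $\e_3$ when $|y|$ is large and $-1\le\tau\le0$. Apply \eqref{Gsmall} and \eqref{ptwise} to $v_k$ and pass to the limit. We find that $u$ and its spatial derivatives are bounded in $\mathcal O\times(-1,0)$, where $\mathcal O\subset D$ is a translate of the cone. By backward uniqueness, $\curl u=0$ there.

For a.e.~$\tau\in(-1,0)$, all the functions $\norm{u(\cdot)}_{L^6(B_R)}^2$, $R\in\mathbb N$, have a Lebesgue point at $\tau$. For such $\tau$ and every $y$, we have $G((y,\tau),s)^2=O(s)$ as $s\to0$. For fixed $s$, $G$ is continuous in the center. So \eqref{Gsmall} and \eqref{ptwise} show, as before, that $u$ is bounded near each point of $D\times\{\tau\}$. Bounded solutions are analytic in the space variable \cite{Kah}. Since $D$ is connected, $\curl u(\tau)=0$ in $D$ for a.e.~$\tau$.

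Outside $D$ we have $\nb u(\tau)=0$ a.e., because $u(\tau)\in H^1_\loc(\R^3)$ vanishes there. Thus $u(\tau)$ is harmonic in $\R^3$ and belongs to $L^3$, so it is zero. It follows that $G(z_0,r_k)\to0$. By \eqref{Gsmall} and Lemma \ref{criterion}, $z_0$ is regular.
\end{proof}

\section{Appendix: Existence of suitable weak solutions}

\begin{proof}[Proof of Theorem \ref{th1}(i)]
We use Leray's approximation. Let $\eta_n$ be standard mollifiers on $\R^3$, and let $v_0^n\in V$ converge to $v_0$ in $H$. For $u\in V$ the field $\eta_n*u$ is divergence free and bounded by $C_n\norm u_2$. Hence
\[
\pd_tv_n+\bA v_n+\PP(w_n\cdot\nb v_n)=0,\qquad w_n=\eta_n*v_n,\qquad v_n(0)=v_0^n
\]
has a solution in $H^1(0,T;H)\cap L^2(0,T;D(\bA))$, which satisfies the energy equality. Lemma \ref{pressure} gives a pressure $\pi_n\in L^2(0,T;L^2_\loc(\bOm))$. We normalize it to have mean zero on a fixed ball in $\Om$. Testing with $\phi v_n\in H^1_0(\Om)$ yields \eqref{LEI} as an equality, with $|v_n|^2w_n\cdot\nb\phi$ as the cubic term.

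The proofs of Lemma \ref{Wlemma} and of \eqref{ppoint} apply to $F=w_n\cdot\nb v_n$, with $w_n$ in the first two factors of $n_R$ and in the $L^3$ norm. Now $\norm{w_n}_{L^2(\R^3)}\le\norm{v_n}_2$ and $\norm{\nb w_n}_{L^2(\R^3)}\le\norm{\nb v_n}_2$. So, for every $R$,
\[
\sup_n\Big(\norm{\pd_tv_n}_{L^q(0,T;H^{-1}(\Om_R))}+\norm{\pi_n}_{L^q(0,T;L^2(\Om_R))}\Big)<\infty .
\]
By \eqref{interp} and the Kolmogorov-Riesz theorem, a subsequence of $v_n$ converges to some $v$ in $L^2_\loc(\R^3\times[0,T])$. By interpolation with the energy bound, it also converges locally in $L^3_{t,x}$ and in $L^{q'}_tL^2_x$. The same is then true of $w_n$. We may assume that $\pi_n$ converges weakly in $L^q(0,T;L^2(\Om_R))$ for every $R$. These convergences allow us to pass to the limit in the equation and on the right side of \eqref{LEI}. On the left side we use lower semicontinuity.
\end{proof}

Finally, let $v$ be any suitable weak solution. For large $R$, \eqref{West} and \eqref{Pest} give $P(R)\le CR^{-1/2}$. That is,
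\[
\norm{\pi-(\pi)_{\Om_R}}_{L^q(0,T;L^2(\Om_R))}\le CR^{\frac2q-1}=o(R).
\]
Take $\phi=\theta(t)\psi(x/R)$ in \eqref{LEI}, where $\psi=1$ near the origin, and let $R\to\infty$. The flux terms tend to zero, and we obtain
\[
\norm{v(t)}_2^2+2\int_s^t\norm{\nb v}_2^2\le\norm{v(s)}_2^2
\]
for $s=0$ and a.e.~$s$, and all $t\ge s$. So $v$ is a Leray-Hopf solution with the strong energy inequality, also when $\Om$ is unbounded.

\begin{thebibliography}{99}\small
\bibitem{ADM} G. Acosta, R. G. Dur\'an and M. A. Muschietti, Solutions of the divergence operator on John domains, Adv. Math. 206 (2006), 373--401.
\bibitem{ABP} D. Albritton, T. Barker and C. Prange, Localized smoothing and concentration for the Navier-Stokes equations in the half space, J. Funct. Anal. 284 (2023).
\bibitem{AL} M. Avellaneda and F.-H. Lin, Compactness methods in the theory of homogenization, Comm. Pure Appl. Math. 40 (1987), 803--847.
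\bibitem{BP} T. Barker and C. Prange, Localized smoothing for the Navier-Stokes equations and concentration of critical norms near singularities, Arch. Ration. Mech. Anal. 236 (2020), 1487--1541.
\bibitem{BP2} T. Barker and C. Prange, From concentration to quantitative regularity: a short survey of recent developments for the Navier-Stokes equations, arXiv:2211.16215.
\bibitem{Boj} B. Bojarski, Remarks on Sobolev imbedding inequalities, Lecture Notes in Math. 1351, Springer, 1988, 52--68.
\bibitem{Breit} D. Breit, Partial boundary regularity for the Navier-Stokes equations in irregular domains, arXiv preprint, 2022.
\bibitem{BS} R. M. Brown and Z. Shen, Estimates for the Stokes operator in Lipschitz domains, Indiana Univ. Math. J. 44 (1995), 1183--1206.
\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier-Stokes equations, Comm. Pure Appl. Math. 35 (1982), 771--831.
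\bibitem{Deu} P. Deuring, The Stokes resolvent in 3D domains with conical boundary points: nonregularity in $L^p$-spaces, Adv. Differential Equations 6 (2001), 175--228.
\bibitem{ESS} L. Escauriaza, G. Seregin and V. \v Sver\'ak, $L_{3,\infty}$-solutions of the Navier-Stokes equations and backward uniqueness, Russian Math. Surveys 58 (2003), 211--250.
\bibitem{GS} J. Geng and Z. Shen, The Neumann problem and Helmholtz decomposition in convex domains, J. Funct. Anal. 259 (2010), 2147--2164.
\bibitem{Gia} M. Giaquinta, Multiple integrals in the calculus of variations and nonlinear elliptic systems, Princeton Univ. Press, 1983.
\bibitem{GSC} P. Gyrya and L. Saloff-Coste, Neumann and Dirichlet heat kernels in inner uniform domains, Ast\'erisque 336 (2011).
\bibitem{HPZ} M. Higaki, C. Prange and J. Zhuge, Large-scale regularity for the stationary Navier-Stokes equations over non-Lipschitz boundaries, Anal. PDE 17 (2024).
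\bibitem{JS} H. Jia and V. \v Sver\'ak, Local-in-space estimates near initial time for weak solutions of the Navier-Stokes equations and forward self-similar solutions, Invent. Math. 196 (2014), 233--265.
\bibitem{Kah} C. Kahane, On the spatial analyticity of solutions of the Navier-Stokes equations, Arch. Ration. Mech. Anal. 35 (1969), 386--405.
\bibitem{KMT} K. Kang, H. Miura and T.-P. Tsai, Short time regularity of Navier-Stokes flows with locally $L^3$ initial data and applications, Int. Math. Res. Not. (2021).
\bibitem{KMT2} K. Kang, H. Miura and T.-P. Tsai, Regular sets and an $\e$-regularity theorem in terms of initial data for the Navier-Stokes equations, Pure Appl. Anal. 3 (2021).
\bibitem{Kuk} I. Kukavica, On partial regularity for the Navier-Stokes equations, Discrete Contin. Dyn. Syst. 21 (2008), 717--728.
\bibitem{LR} P. G. Lemari\'e-Rieusset, The Navier-Stokes equations in the critical Morrey-Campanato space, Rev. Mat. Iberoam. 23 (2007), 897--930.
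\bibitem{LS} L. Li and V. \v Sver\'ak, Backward uniqueness for the heat equation in cones, Comm. Partial Differential Equations 37 (2012), 1414--1429.
\bibitem{MS} A. Mikhailov and T. Shilkin, $L_{3,\infty}$-solutions to the 3D Navier-Stokes system in a domain with a curved boundary, Zap. Nauchn. Sem. POMI 336 (2006), 133--152.
\bibitem{MW} M. Mitrea and M. Wright, Boundary value problems for the Stokes system in arbitrary Lipschitz domains, Ast\'erisque 344 (2012).
\bibitem{Sch} V. Scheffer, Hausdorff measure and the Navier-Stokes equations, Comm. Math. Phys. 55 (1977), 97--112.
\bibitem{Se1} G. Seregin, Local regularity of suitable weak solutions to the Navier-Stokes equations near the boundary, J. Math. Fluid Mech. 4 (2002), 1--29.
\bibitem{Se2} G. Seregin, On smoothness of $L_{3,\infty}$-solutions to the Navier-Stokes equations up to boundary, Math. Ann. 332 (2005), 219--238.
\bibitem{SSS} G. Seregin, T. Shilkin and V. Solonnikov, Boundary partial regularity for the Navier-Stokes equations, Zap. Nauchn. Sem. POMI 310 (2004), 158--190.
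\bibitem{Serrin} J. Serrin, On the interior regularity of weak solutions of the Navier-Stokes equations, Arch. Ration. Mech. Anal. 9 (1962), 187--195.
\bibitem{Shen} Z. Shen, Resolvent estimates in $L^p$ for the Stokes operator in Lipschitz domains, Arch. Ration. Mech. Anal. 205 (2012), 395--424.
\bibitem{SvW} H. Sohr and W. von Wahl, On the regularity of the pressure of weak solutions of Navier-Stokes equations, Arch. Math. 46 (1986), 428--439.
\bibitem{Vas} A. Vasseur, A new proof of partial regularity of solutions to Navier-Stokes equations, NoDEA Nonlinear Differential Equations Appl. 14 (2007), 753--785.
\end{thebibliography}
\end{document}
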